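\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}[theorem]
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\restriction}{\mathbin\upharpoonright}
\newcommand{\s}{\subseteq}
\newcommand{\Pow}{\mathcal{P}}
\newcommand{\Her}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\zf}{\mathsf{ZF}}
\newcommand{\zfc}{\mathsf{ZFC}}
\newcommand{\dc}{\mathsf{DC}}
\newcommand{\gch}{\mathsf{GCH}}
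\newcommand{\sch}{\mathsf{SCH}}
\newcommand{\psp}{\mathsf{PSP}}
\newcommand{\AP}{\mathsf{AP}}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\ord}{Ord}

\title{Higher Solovay Models at $\aleph_\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bring the higher Solovay model down to the first singular cardinal. From the hypotheses that Poveda and Thei use at a large singular cardinal, we obtain a model of $\zfc$ in which $\aleph_\omega$ is a strong limit and every subset of ${}^\omega\aleph_\omega$ in $L(\Pow(\aleph_\omega))$ has the $\aleph_\omega$-Perfect Set Property. Starting instead from $I_0$, we also make $\aleph_{\omega+1}$ measurable in $L(\Pow(\aleph_\omega))$. Our results answer both parts of a question of Poveda and Thei.
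\end{abstract}

\maketitle

\section{Introduction}

Solovay \cite{Sol} showed that once an inaccessible cardinal is L\'evy collapsed to $\omega_1$, all sets of reals in $L(\mathbb R)$ have the classical regularity properties. His proof rests on two features of the collapse. Each real is generic for a small poset, and the final model is homogeneous over each of these small extensions.

At a strong limit cardinal $\kappa$ of countable cofinality, the counterpart of $L(\mathbb R)$ is $L(\Pow(\kappa))$. Its theory was first developed under Woodin's axiom $I_0(\kappa)$, which provides an elementary $j\colon L(V_{\kappa+1})\to L(V_{\kappa+1})$ with $\crit(j)<\kappa$. Under this axiom, in $L(\Pow(\kappa))$ the cardinal $\kappa^+$ is measurable, the $\kappa$-Perfect Set Property holds, and there are no scales \cite{Woo,Cra15,ShiTrang}. Dimonte, Poveda and Thei \cite{DPT} obtained the perfect set property from supercompactness, using Merimovich's forcing \cite{Mer}. Poveda and Thei \cite[Theorem 1.1]{PT} then recovered much of the $I_0$-combinatorics in the same model.

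In all of these results $\kappa$ is a limit of inaccessible cardinals. This paper is concerned with the following problem:
\begin{quote}
Can $L(\Pow(\aleph_\omega))$ have the same structure theory, with $\aleph_\omega$ a strong limit?
\end{quote}
The last question of \cite{PT} is an instance of it. It asks whether $\aleph_{\omega+1}$ can be measurable in $\HOD_{\Pow(\aleph_\omega)}$, and whether it can be measurable in $L(\Pow(\aleph_\omega))$. Our first theorem has exactly the hypotheses of \cite[Theorem 1.1]{PT}.

\begin{theorem}[Main theorem]\label{thm: main}
Assume $\gch$, and suppose that $\kappa$ is ${<}\lambda$-supercompact for an inaccessible $\lambda>\kappa$. There is a generic extension $W$ in which $\kappa=\aleph_\omega$ is a strong limit, $\lambda=\aleph_{\omega+1}$, and $L(\Pow(\aleph_\omega))$ satisfies $\zf+\dc_{\aleph_\omega}$ together with the following:
\begin{enumerate}
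\item all subsets of ${}^\omega\aleph_\omega$ have the $\aleph_\omega$-Perfect Set Property;
\item $\aleph_\omega$ carries no scale;
\item $\sch_{\aleph_\omega}$ and $\diamondsuit_{\aleph_{\omega+1}}$ fail;
\item $\aleph_{\omega+1}$ does not inject into $\Pow(\aleph_\omega)$;
\item $\AP_{\aleph_\omega}$ fails;
\item some $\aleph_\omega$-mad family has size $\aleph_\omega$.
\end{enumerate}
If $U\in V$ is a normal measure on $\lambda$, then moreover:
\begin{enumerate}
\item[$(\aleph)$] $\aleph_{\omega+1}$ is measurable in $L(\Pow(\aleph_\omega),U)^W$;
\item[$(\beth)$] in a $\lambda$-distributive extension of $W$, the club filter on $\lambda$ restricted to the $V$-regular cardinals is an $L(\Pow(\aleph_\omega),U)$-ultrafilter;
\item[$(\gimel)$] in a generic extension of $V$ with the same subsets of $\kappa$ as $W$, the cardinal $\aleph_{\omega+1}$ is measurable in $\HOD_{\Pow(\aleph_\omega)}$.
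\end{enumerate}
\end{theorem}

The only clause of \cite[Theorem 1.1]{PT} missing here is the definable partition relation, which is refutable at $\aleph_\omega$ (Remark~\ref{rem: partition}). From a stronger hypothesis we can dispense with the parameter $U$.

\begin{theorem}\label{thm: I0}
Assume that $I_0(\kappa)$ holds and that $\gch$ holds below $\kappa$. Then a full support product of L\'evy collapses forces that $\kappa=\aleph_\omega$ is a strong limit and
$$L(\Pow(\aleph_\omega))\models\text{``$\aleph_{\omega+1}$ is measurable''}.$$
Clauses (1)--(6) of Theorem~\ref{thm: main} also hold in this model.
\end{theorem}

The hypothesis of Theorem~\ref{thm: I0} is consistent relative to $I_0$ \cite{DF}. Thus both parts of the question of Poveda and Thei have a positive answer.

\smallskip

The closest earlier theorem at $\aleph_\omega$ is due to Apter and Magidor \cite{AM}. From a $2^\lambda$-supercompact $\kappa$ below a measurable $\lambda$, they built a model of $\zf+\forall n\,\dc_{\aleph_n}$ in which $\aleph_{\omega+1}$ is measurable. Clauses $(\aleph)$ and $(\gimel)$ are close relatives of their result. The main new conclusions here are the perfect set property and the measure inside $L(\Pow(\aleph_\omega))$ itself. Dimonte \cite{DimGen} derived $I_0$-like properties of $L(\Pow(\aleph_\omega))$ from a generic form of $I_0$, which implies that $\aleph_\omega$ is J\'onsson and is not known to be consistent. For large cardinal properties of successors of singulars in $\HOD$ and in the models $\HOD_x$, see \cite{AIM,GM,BH,BLS}. To our recollection, an early preprint version of \cite{PT} announced a Solovay-type model at $\aleph_\omega$; the current version makes no such claim.

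\smallskip

The arguments of \cite{DPT,PT} use the Prikry-type structure of the forcing and of its projections. We show that two properties of the \emph{extension} suffice, whatever forcing produced it: every subset of $\kappa$ is generic for a small poset, and every ordinal below $\lambda$ is a countable union of ground model sets of size less than $\kappa$. We then show that both properties survive the full support collapse of $\kappa$ to $\aleph_\omega$. So there is no need to interleave collapses with a Prikry-type forcing. This approach is modelled on Woodin's characterization of the classical Solovay model (see \cite{BB}). A related axiomatization of higher Solovay models is due to Straffelini and Thei \cite{ST}. Theorem~\ref{thm: I0} also uses a variant of the generic absoluteness theorem of Woodin and Cramer \cite{Woo,Cra17}, for which we give a direct proof.

\smallskip

Section~\ref{sec: prelim} introduces Solovay extensions and develops the tools for working with them. Section~\ref{sec: comb} proves Theorem~\ref{thm: main}, and Section~\ref{sec: I0} proves Theorem~\ref{thm: I0}. Section~\ref{sec: questions} lists two open questions.

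\section{Preliminaries}\label{sec: prelim}

All models are transitive, and they satisfy $\zfc$ unless we say otherwise. Generic extensions are by set forcing. We write $\Her(\theta)$ for the collection of sets of hereditary size less than $\theta$, and $L(\Pow(\kappa),\vec x)$ for the least inner model of $\zf$ having $\Pow(\kappa)$ and $\vec x$ as elements. We use two standard facts: $L(\Pow(\kappa))$ includes $\Her(\kappa^+)$, and it satisfies $\dc_\kappa$ \cite[\S2.1]{PT}.

\subsection{Review of the combinatorial notions}
Let $\kappa$ be a singular strong limit cardinal of cofinality $\omega$. We follow the definitions of \cite{PT}. The space ${}^\omega\kappa$ carries the product topology and ${}^\kappa2$ the bounded topology. A set $A\s{}^\omega\kappa$ has the $\kappa$-$\psp$ if $|A|\leq\kappa$ or $A$ includes a closed homeomorphic copy of ${}^\kappa2$. A scale at $\kappa$ has length $\kappa^+$, and $\sch_\kappa$ says that $\Pow(\kappa)$ is in bijection with $\kappa^+$. About $\AP_\kappa$ we only need that it provides a sequence $\langle C_\alpha\mid\alpha<\kappa^+\rangle$ in which, for limit $\alpha$, the set $C_\alpha$ is cofinal in $\alpha$ of order type $\cf(\alpha)$.

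We refer to (1)--(6) also for their versions with $\kappa$ in place of $\aleph_\omega$.

\begin{lemma}\label{lem: consequences}
Let $N$ be an inner model of $\zf$ with $\Pow(\kappa)\in N$. Then (6) holds in $N$. If (4) holds in $N$, so do (2), (3) and (5).
\end{lemma}
\begin{proof}
As observed in \cite{PT}, the Erd\H os--Hechler theorem \cite{EH} gives a $\kappa$-mad family of size $\kappa$, and this family lies in $\Her(\kappa^+)\s N$. A scale yields an injection of $\kappa^+$ into $\Pow(\kappa)$. So do $\sch_\kappa$ and $\diamondsuit_{\kappa^+}$, since each makes $\Pow(\kappa)$ well-orderable. Finally, if $\vec C$ witnesses $\AP_\kappa$, then no ordinal in $(\kappa,\kappa^+)$ is regular in $L[\vec C]$. That model then computes $\kappa^+$ correctly, and so contains such an injection.
\end{proof}

\subsection{Solovay extensions}
Let $M\s W$ be models and let $\kappa\in M$ be an uncountable cardinal of $W$. A set $x\in M$ is \emph{small} if $|x|^M<\kappa$. We say that $W$ \emph{covers} $X\in M$ (over $M$) if $W$ contains an $\omega$-sequence of small sets with union $X$. We write $M\s_\kappa W$ if the two models have the same bounded subsets of $\kappa$. In that case, any subset of a small set that lies in $W$ lies in $M$.

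\begin{definition}\label{def: Solovay}
Let $\lambda$ be inaccessible in $V$ and let $\kappa<\lambda$. A generic extension $W$ of $V$ is a \emph{$(\kappa,\lambda)$-Solovay extension} if:
\begin{enumerate}
\item[(S1)] in $W$, $\kappa$ is a singular strong limit cardinal of cofinality $\omega$;
\item[(S2)] (Covering) $W$ covers every $\theta<\lambda$ over $V$;
\item[(S3)] (Capturing) every $a\in\Pow(\kappa)^W$ lies in a \emph{small extension}, that is, in a model $V[g]$ where $g\in W$ is $V$-generic for a poset in $V_\lambda$.
\end{enumerate}
A \emph{base} is a small extension $M$ such that $M\s_\kappa W$.
\end{definition}

We omit $(\kappa,\lambda)$ when it is understood. By (S2) and (S3), $\lambda=(\kappa^+)^W$ and every element of $\Her(\lambda)^W$ lies in a small extension. Since $\Her(\kappa)^W\in\Her(\lambda)^W$, every such element even lies in a base. By the intermediate model theorem, $V[a]$ is a small extension for each $a\in\Pow(\kappa)^W$, and $W$ is a Solovay extension of each small extension. A small extension of a small extension is again small over $V$.

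A \emph{Solovay poset} is a poset forcing that the extension is Solovay and has no new bounded subsets of $\kappa$.

\begin{fact}[\cite{Mer,GM,DPT}; see {\cite[\S2.2]{PT}}]\label{fact: Mer}
Assume $\gch$, let $\lambda>\kappa$ be inaccessible, and let $j\colon V\to M$ witness that $\kappa$ is ${<}\lambda$-supercompact; that is, $\crit(j)=\kappa$, $j(\kappa)\geq\lambda$ and ${}^{<\lambda}M\s M$. Then Merimovich's forcing derived from $j$ is a Solovay poset.
\end{fact}

Indeed, this forcing gives $\kappa$ cofinality $\omega$ without adding bounded subsets to it, and (S3) is the capturing lemma \cite[Lemma 4.10]{DPT}. Property (S2) is the way it collapses cardinals. Given a condition in the generic with domain $d\supseteq[\kappa,\theta)$, the generic selects an $\omega$-sequence of $d$-objects from its tree. The domains of these objects are small sets whose union is $d$.

\subsection{The covering tool box}
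We prove versions of the interpolation and constellation lemmas of \cite{DPT} that make no assumption on the structure of the posets.

A \emph{problem} in a model $M$ is a triple $(X,Y,\mathcal F)\in M$, where $\mathcal F$ is a set of finite partial functions from $X$ to $Y$. A partial function is \emph{admissible} if all its finite subfunctions are in $\mathcal F$. A \emph{solution} is an admissible total function $f\colon X\to Y$, not necessarily in $M$.

A \emph{position} is a finite sequence $s=\langle(x_i,c_i,f_i)\mid i<n\rangle\in M$ such that for all $m\leq i<n$:
\begin{itemize}
\item $x_i\s X$ is small and $c_i\colon x_i\to\omega$;
\item $f_i$ is admissible and $f_m\s f_i$;
\item if $u\in x_m$ and $c_m(u)\leq i$, then $u\in\dom(f_i)$.
\end{itemize}
Thus $c_m(u)$ is a deadline for choosing the value at $u$. Put $f_s=\bigcup_{i<n}f_i$. If $\langle s_n\mid n<\omega\rangle$ is a strictly increasing chain of positions whose sets $x_i$ exhaust $X$, then $\bigcup_nf_{s_n}$ is a solution.

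A set $S$ of positions is \emph{safe} if for every $s\in S$ and every small $x\s X$ there are $c,f$ with $s^\smallfrown(x,c,f)\in S$. In $M$, start from the set of all positions and transfinitely discard those at which this requirement fails. What remains is a safe set $T\in M$, the \emph{kernel} of the problem. By induction along this process, every safe set in any outer model of $M$ is included in $T$.

\begin{lemma}\label{lem: kernel}
If $M\s_\kappa W$, and $W$ covers $Y$ and contains a solution, then $\emptyset\in T$.
\end{lemma}
\begin{proof}
In $W$, let $f$ be a solution and let $\langle y_n\mid n<\omega\rangle$ be an increasing sequence of small sets with union $Y$. Put $c(u)=\min\{n\mid f(u)\in y_n\}$. Given small $x_0,\dots,x_{n-1}\s X$, let
$$c_i=c\restriction x_i,\qquad f_i=f\restriction\{u\in x_0\cup\dots\cup x_i\mid c(u)\leq i\}.$$
These are subsets of the small sets $x_i\times\omega$ and $(x_0\cup\dots\cup x_i)\times y_i$, so they belong to $M$. The positions obtained in this way form a safe set containing $\emptyset$.
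\end{proof}

\begin{lemma}[Interpolation]\label{lem: interpolation}
Let $M\s_\kappa W_0$ and $M\s_\kappa W_1$. Let $q\in\bQ\in M$, and suppose that both $W_0$ and $W_1$ cover $\Pow(\bQ)^M$. If $W_0$ contains an $M$-generic filter on $\bQ$ through $q$, then so does $W_1$.
\end{lemma}
\begin{proof}
Let $X$ be the set of dense subsets of $\bQ$ in $M$, and let $Y=\bQ$. Let $\mathcal F$ consist of the finite $e$ such that $e(D)\in D$ for all $D\in\dom(e)$ and $\ran(e)\cup\{q\}$ has a lower bound. There is a solution in $W_0$, so $\emptyset\in T$. Feeding a cover of $X$ into $T$ produces a solution $f\in W_1$. The set $\ran(f)\cup\{q\}$ is pairwise compatible and meets every $D\in X$. Hence its upward closure is an $M$-generic filter.
\end{proof}

\begin{lemma}[Constellation]\label{lem: constellation}
Let $\bP$ be a Solovay poset in $M$ and let $r\in\bP$. Suppose that $M\s_\kappa W$ and that $W$ covers every $\theta<\lambda$.
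\begin{enumerate}
\item[(a)] In a generic extension of $W$ there is an $M$-generic $G^*\s\bP$ with $r\in G^*$ and $\Pow(\kappa)^{M[G^*]}\s W$.
\item[(b)] If $W$ is a Solovay extension of $M$, we may require $\Pow(\kappa)^{M[G^*]}=\Pow(\kappa)^W$.
\end{enumerate}
\end{lemma}
In (a), $M$ is allowed to be a set in $W$.
\begin{proof}
In this proof a \emph{name} is an element of $\Pow(\kappa\times\bP)^M$, read as a name for a subset of $\kappa$. Let $\chi$ be the number of names in $M$. Let $\Omega$ be a generic extension of $W$ in which $\chi$ and $\Pow(\kappa)^W$ are countable.

Consider triples $(p,\vec\tau,\vec a)$, where $p\in\bP$, $\vec\tau$ is a finite sequence of names, and $\vec a$ is a sequence of subsets of $\kappa$ of the same length. The triple is \emph{realizable} if some $M$-generic $G\in\Omega$ satisfies $p\in G$ and $\vec\tau_G=\vec a$. Once $\chi$ is countable, the existence of such a $G$ is a $\Sigma^1_1$ statement in the codes. So, by $\Sigma^1_1$-absoluteness and the homogeneity of the collapse, every model $M'$ with $M\s M'\s\Omega$ and $\vec a\in M'$ defines realizability correctly, by the formula ``$\Col(\omega,\chi)$ forces that there is such a $G$''.

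\begin{claim}
Let $(p,\vec\tau,\vec a)$ be realizable, with $\vec a\in W$.
\begin{enumerate}
\item[(i)] For every name $\sigma$ there is $b\in W$ such that $(p,\vec\tau{}^\smallfrown\sigma,\vec a{}^\smallfrown b)$ is realizable.
\item[(ii)] In case (b), for every $b\in\Pow(\kappa)^W$ there is a name $\sigma$ such that $(p,\vec\tau{}^\smallfrown\sigma,\vec a{}^\smallfrown b)$ is realizable.
\end{enumerate}
\end{claim}
\begin{proof}[Proof of claim]
Let $G$ realize the triple and put $M'=M[\vec a]$. Then $M[G]$ is a Solovay extension of $M'$. Also $M'\s_\kappa M[G]$ and $M'\s_\kappa W$, and both $M[G]$ and $W$ cover every element of $V_\lambda^{M'}$.

(i) Write $\sigma_G=\dot b_h$, where $h\in M[G]$ is $M'$-generic for a poset in $V^{M'}_\lambda$. Some $q\in h$ forces that $(p,\vec\tau{}^\smallfrown\sigma,\vec a{}^\smallfrown\dot b)$ is realizable. Lemma~\ref{lem: interpolation} gives an $M'$-generic $h'\in W$ through $q$. Take $b=\dot b_{h'}$.

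(ii) Now $W$ is also a Solovay extension of $M'$. Write $b=\dot b_h$, where $h\in W$ is $M'$-generic for a poset in $V^{M'}_\lambda$. If the conclusion fails, some $q\in h$ forces that $\dot b\s\kappa$ and that $(p,\vec\tau{}^\smallfrown\sigma,\vec a{}^\smallfrown\dot b)$ is realizable for no name $\sigma$. Lemma~\ref{lem: interpolation} gives an $M'$-generic $h'\in M[G]$ through $q$. But $\dot b_{h'}=\sigma_G$ for some name $\sigma$, so $G$ realizes $(p,\vec\tau{}^\smallfrown\sigma,\vec a{}^\smallfrown\dot b_{h'})$. This contradicts the choice of $q$.
\end{proof}

The condition of a realizable triple can also be strengthened into any dense set of $M$, by working inside a realizing filter. So in $\Omega$ we can build an $\omega$-chain of realizable triples $(p_n,\vec\tau_n,\vec a_n)$ with $\vec a_n\in W$, starting from $(r,\emptyset,\emptyset)$, such that the $p_n$ generate an $M$-generic filter $G^*$ and every name occurs in some $\vec\tau_n$. In case (b) we also let every $b\in\Pow(\kappa)^W$ occur in some $\vec a_n$.

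Suppose that $\sigma$ is paired with $b$ along the chain, and let $\xi<\kappa$. For large $n$ the condition $p_n$ decides ``$\xi\in\sigma$''. By realizability, it decides it positively exactly when $\xi\in b$. Hence $\sigma_{G^*}=b$, and both parts follow.
\end{proof}

Call a formula $\varphi(\vec x)$ \emph{local} if it has the form ``$L(\Pow(\kappa),\vec x)\models\psi(\kappa,\vec x)$''.

\begin{lemma}[Homogeneity]\label{lem: homogeneity}
For every local $\varphi$ there is a formula $\varphi^*$, with parameters $\kappa$ and $\lambda$, such that whenever $W$ is a Solovay extension of $M$, $M\s_\kappa W$ and $\vec x\in M$,
$$W\models\varphi(\vec x)\iff M\models\varphi^*(\vec x).$$
\end{lemma}
\begin{proof}
Let $\varphi^*(\vec x)$ say that some condition in some Solovay poset forces $\varphi(\vec x)$. The forward implication follows from the forcing theorem. For the converse, Lemma~\ref{lem: constellation}(b) gives a model $M[G^*]$ of $\varphi(\vec x)$ with the same $L(\Pow(\kappa),\vec x)$ as $W$.
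\end{proof}

Let $W$ be a Solovay extension of $V$ and put $P=\Pow(\kappa)^W$. Then
$$V(P)=\bigcup_{v\in V}L(P,v)$$
is the least inner model of $\zf$ that includes $V\cup\{P\}$. Each of its elements has the form $\{x\mid W\models\varphi(x,v,a)\}$ with $\varphi$ local, $v\in V$ and $a\in P$.

\begin{cor}\label{cor: capturing}
Every subset of $V$ that belongs to $V(P)$ belongs to a base.
\end{cor}
\begin{proof}
Take $\varphi,v,a$ defining the set, and a base $M$ containing $a$. Then $\varphi^*(x,v,a)$ defines the set in $M$.
\end{proof}

\section{Combinatorics in $L(\Pow(\aleph_\omega))$}\label{sec: comb}

The main theorem rests on the following two results. The first applies to Merimovich's model as a special case.

\begin{theorem}\label{thm: abstract}
Let $W$ be a $(\kappa,\lambda)$-Solovay extension of $V$ and let $P=\Pow(\kappa)^W$. Let $N$ be an inner model of $\zf$ with $P\in N\s V(P)$. Then (1)--(6) hold at $\kappa$ in $N$. If $U\in N$ is a normal measure on $\lambda$ in $V$, then $U$ generates a normal measure on $\kappa^+$ in $N$.
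\end{theorem}

Let $\kappa$ be a singular strong limit of cofinality $\omega$. A \emph{collapsing sequence} is a sequence of cardinals $\omega=\nu_0<\nu_1<\cdots$, cofinal in $\kappa$, such that $\nu_{n+1}^{\nu_n}=\nu_{n+1}$ for all $n$. Such sequences exist because $\kappa$ is a strong limit. The associated poset is the full support product
$$\bC=\prod_{n<\omega}\Col(\nu_n^+,\nu_{n+1}).$$

\begin{theorem}\label{thm: preservation}
Let $W$ be a $(\kappa,\lambda)$-Solovay extension of $V$, and let $H$ be $W$-generic for the poset associated to a collapsing sequence in $W$. Then $W[H]$ is a $(\kappa,\lambda)$-Solovay extension of $V$ in which $\kappa=\aleph_\omega$.
\end{theorem}

\subsection{The Perfect Set Property}

\begin{proof}[Proof of Theorem~\ref{thm: abstract}]
By Corollary~\ref{cor: capturing}, a $\lambda$-sequence of subsets of $\kappa$ in $N$ lies in a base, where $\lambda$ is inaccessible. This gives (4), and Lemma~\ref{lem: consequences} gives (2), (3), (5) and (6). Likewise, a regressive function on $\lambda$ in $N$ lies in a base. By the L\'evy--Solovay theorem it is constant on a set in $U$. This proves the last assertion.

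For (1), let $A=\{y\mid W\models\varphi(y,v,a)\}$ be a subset of ${}^\omega\kappa$, with $\varphi$ local, $v\in V$ and $a\in P$. Let $M$ be a base containing $a$. If $A\s M$, then $|A|\leq\kappa$ in $W$, and hence in $N$.

Otherwise some element of $A\setminus M$ has the form $\dot y_h$, where $h\in W$ is $M$-generic for some $\bQ\in V_\lambda^M$. By Lemma~\ref{lem: homogeneity} applied to $M[h]$, after restricting $\bQ$ we may assume that it forces $\dot y\in{}^\omega\kappa\setminus M$ and $\varphi^*(\dot y,v,a)$. The same lemma now shows that $\dot y_{h'}\in A\setminus M$ for \emph{every} $M$-generic $h'\in W$.

Let $\mathcal D$ be the set of dense subsets of $\bQ$ in $M$. Consider the problem with $X=\omega\sqcup\mathcal D$ and $Y=\kappa\sqcup\bQ$ in which a finite $e$ belongs to $\mathcal F$ when:
\begin{itemize}
\item $e(D)\in D$ for all $D\in\dom(e)\cap\mathcal D$, and
\item some condition below all these $e(D)$ forces $e\restriction\omega\s\dot y$.
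\end{itemize}
The filter $h$ yields a solution, so the kernel $T$ contains $\emptyset$. Conversely, any solution $f\in W$ generates an $M$-generic $h'$ with $\dot y_{h'}=f\restriction\omega$. Therefore
\begin{equation}\tag{$*$}
f\restriction\omega\in A\setminus M\quad\text{for every solution }f\in W.
\end{equation}
Fix in $W$ a cover $\langle x_n\mid n<\omega\rangle$ of $X$.

\begin{claim}
For all $s\in T$ and $\mu<\kappa$ there is $m<\omega$ such that the set
$$Z_m=\{f_t(m)\mid s\sqsubseteq t\in T,\ m\in\dom(f_t)\}$$
has size at least $\mu$.
\end{claim}
\begin{proof}[Proof of claim]
Otherwise $Z=\bigcup_mZ_m$, which belongs to $M$, is small. Extend $s$ inside $T$ by feeding in the sets $x_n$. We get a solution $f\in W$ with $f\restriction\omega\s\omega\times Z$. Then $f\restriction\omega\in M$, contradicting $(*)$.
\end{proof}

Work in $W$. Cutting $\kappa$ into $\omega$ bounded intervals identifies ${}^\kappa2$ with a product $\prod_n\mu_n$ of discrete spaces, where each $\mu_n<\kappa$. Using the claim and the safety of $T$, choose $s_u\in T$ and $m_u<\omega$ for $u\in\bigcup_n\prod_{i<n}\mu_i$ so that, for $u$ of length $n$:
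\begin{itemize}
\item each $s_{u^\smallfrown\alpha}$ properly extends $s_u$, and its last small set is $x_n$;
\item the values $f_{s_{u^\smallfrown\alpha}}(m_u)$, for $\alpha<\mu_n$, are defined and pairwise distinct.
\end{itemize}
Put $\iota(z)=\bigcup_nf_{s_{z\restriction n}}\restriction\omega$. This map is continuous, and by $(*)$ it takes values in $A$. Moreover, $z(n)$ is determined by $u=z\restriction n$ and $\iota(z)(m_u)$. It follows that $\iota$ is injective, and that a sequence $\langle z_k\rangle$ converges whenever $\langle\iota(z_k)\rangle$ does. So $\iota$ is an embedding with closed range. It is coded in $\Her(\kappa^+)$, and hence belongs to $N$.
\end{proof}

\subsection{Collapsing to $\aleph_\omega$}
Factor $\bC$ as $\bC_{<n}\times\bC_{\geq n}$. Then $|\bC_{<n}|\leq\nu_n$ and $\bC_{\geq n}$ is $\nu_n^+$-closed. In particular $\bC$ is $\sigma$-closed. We begin with some standard consequences.

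\begin{lemma}\label{lem: collapse}
Let $W$ be any model in which $\kappa$ is a singular strong limit of cofinality $\omega$, and let $H\s\bC$ be $W$-generic.
\begin{enumerate}
\item[(a)] For every $f\colon\kappa\to\ord$ in $W[H]$ there is $\langle\tau_n\mid n<\omega\rangle\in W$ such that $\tau_n$ is a $\bC_{<n}$-name of size at most $\nu_n$ and $f\restriction\nu_n=(\tau_n)_{H_{<n}}$.
\item[(b)] In $W[H]$, $\kappa=\aleph_\omega$ is a strong limit and $(\kappa^+)^W=\aleph_{\omega+1}$.
\item[(c)] $L(\Pow(\kappa))^{W[H]}=L(\Pow(\kappa))^W[H]$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Easton's lemma, every $\nu_n$-sequence of ordinals in $W[H]$ lies in $W[H_{<n}]$. Together with $\sigma$-closure this gives (a). It also shows that $\kappa$ remains a strong limit, and that $\kappa^+$ and each $\nu_n^+$ remain regular. All other uncountable cardinals below $\kappa$ are collapsed, so (b) holds.

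In (c), the inclusion from left to right follows from (a). Conversely, the left side contains $\Her(\kappa)^W$ and $\langle H_{<n}\mid n<\omega\rangle$. By $\sigma$-closure,
$$\Pow(\kappa)^W=\{b\in\Pow(\kappa)^{W[H]}\mid\forall n\ b\cap\nu_n\in\Her(\kappa)^W\}.$$
Also $H=\{p\in\bC\mid\forall n\ p\restriction n\in H_{<n}\}$. So the left side contains $\Pow(\kappa)^W$ and $H$.
\end{proof}

The key point is that covering provides master conditions over every base.

\begin{lemma}\label{lem: master}
Let $W$ be a Solovay extension, let $p\in\bC$, and let $M$ be a base containing $p$ and the collapsing sequence. Then some $q\leq p$ forces that $\dot H\cap M$ is $M$-generic for $\bC^M=\bC\cap M$.
\end{lemma}
\begin{proof}
The factors of $\bC$ are the same in $M$ and $W$, and $\bC^M\in V_\lambda^M$. By covering, the family of dense open subsets of $\bC^M$ in $M$ is a union $\bigcup_k\mathcal D_k$, where $\mathcal D_k\in M$ and $|\mathcal D_k|^M\leq\nu_{n_k}$ for some $n_k<\omega$.

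We define in $W$ a decreasing sequence of conditions $p_k\in\bC^M$, with $p_0=p$. Given $p_k$, put $n=n_k$ and work in $M$. For $D\in\mathcal D_k$ and $s\in\bC_{<n}$, the set
$$\{t\in\bC^M_{\geq n}\mid\exists s'\leq s\ (s'{}^\smallfrown t\in D)\}$$
is dense open. There are at most $\nu_n$ such sets. So there is $p_{k+1}\leq p_k$ whose tail $t_k=p_{k+1}\restriction[n,\omega)$ lies in all of them. Thus $\{s\mid s^\smallfrown t_k\in D\}$ is dense in $\bC_{<n}$ for every $D\in\mathcal D_k$.

Let $q\in\bC$ be a lower bound of the $p_k$, and let $H\ni q$ be $W$-generic. The set $H\cap M$ is a filter, being closed under coordinatewise unions of pairs. Given $D\in\mathcal D_k$, choose $s\in H_{<n_k}$ with $s^\smallfrown t_k\in D$. This condition belongs to $H\cap M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: preservation}]
Lemma~\ref{lem: collapse}(b) gives (S1) and $\kappa=\aleph_\omega$. Property (S2) is inherited from $W$. For (S3), let $a\in\Pow(\kappa)^{W[H]}$. Lemma~\ref{lem: collapse}(a), applied to the characteristic function of $a$, gives a sequence $\vec\tau\in\Her(\lambda)^W$. By Lemma~\ref{lem: master} and density, there is a base $M$ of $W$, containing $\vec\tau$ and the collapsing sequence, such that $H\cap M$ is $M$-generic for $\bC^M$. Then $M[H\cap M]$ is a small extension of $V$. It contains $\vec\tau$ and $\langle H_{<n}\mid n<\omega\rangle$, so it contains $a$.
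\end{proof}

\subsection{Proof of the main theorem}
Let $G$ be generic for Merimovich's forcing, let $H\s\bC$ be $V[G]$-generic, and put $W=V[G][H]$ and $P=\Pow(\kappa)^W$. By Fact~\ref{fact: Mer} and Theorem~\ref{thm: preservation}, $W$ is a Solovay extension of $V$ in which $\kappa=\aleph_\omega$. Theorem~\ref{thm: abstract} yields (1)--(6) and $(\aleph)$.

\smallskip

For $(\beth)$, let $R$ be the set of $V$-regular cardinals in $(\kappa,\lambda)$. We use the club shooting of Ben-Neria and Hayut \cite{BH}, as in \cite[\S3.6]{PT}. It gives an extension $V[G][C]$ of $V[G]$ with no new $\kappa$-sequences of ordinals, in which $R$ is stationary and $R\setminus B$ is nonstationary for every $B\in U$. Take $C$ generic over $W$. Then $H$ is generic over $V[G][C]$, where $\bC$ has the same definition.

By Lemma~\ref{lem: collapse}(a) applied in $V[G][C]$, every $\kappa$-sequence of ordinals in $W[C]$ lies in $W$. By covering, the members of $R$ have cofinality $\omega$ in $V[G]$. So the $\sigma$-closed poset $\bC$ preserves the stationarity of $R$. Finally, by Theorem~\ref{thm: abstract}, every subset of $\lambda$ in $L(P,U)$ includes or is disjoint from a member of $U$. This proves $(\beth)$.

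\smallskip

For $(\gimel)$, let $F$ be $W$-generic for the poset ${}^{<\lambda}P$, ordered by extension. This poset is $\lambda$-closed in $W$, and it is weakly homogeneous in $V(P)$. As $F$ well-orders $P$, the model $W_1=V(P)[F]$ satisfies $\zfc$. It lies between $V$ and $W[F]$, so it is a generic extension of $V$, and $\Pow(\kappa)^{W_1}=P$.

Let $z\in V$ be a set of ordinals coding $U$. Let $W_2$ be an extension of $W_1$ by the usual Easton product that codes $z$ into the continuum function, far above $\lambda$ where $\gch$ holds. This product adds no subsets of $\kappa$, is weakly homogeneous, and is ordinal definable from $z$. So every statement about $W_2$ with parameters in $V(P)$ is decided over $V(P)$ by the trivial condition of the two-step iteration. By $\in$-induction, $\HOD_P^{W_2}\s V(P)$. Since $P$ and $U$ belong to $\HOD_P^{W_2}$, Theorem~\ref{thm: abstract} shows that $U$ generates a normal measure there.\qed

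\begin{remark}\label{rem: partition}
The relation $\aleph_\omega\xrightarrow{\mathrm{OD}}(\omega)^\omega_{V_\mu}$ always fails in $L(\Pow(\aleph_\omega))$ for $\mu=\omega_1$. Color $s$ by the set of all well-orderings of subsets of $V_{\omega+\omega}$ that have order type $\min(s)$. This color determines $\min(s)$, so no infinite set is homogeneous.
\end{remark}

\section{Measurability in $L(\Pow(\aleph_\omega))$}\label{sec: I0}

In this section we assume $I_0(\kappa)$ and $\gch$ below $\kappa$. Since $|V_\kappa|=\kappa$, we have $L(\Pow(\kappa))=L(V_{\kappa+1})$.

\begin{fact}[Woodin \cite{Woo}; see \cite{DimI0}]\label{fact: I0}
The cardinal $\kappa^+$ is measurable in $L(V_{\kappa+1})$. Moreover, there is an iterable $I_0$-embedding $j$. That is, letting $\langle\kappa_n\mid n<\omega\rangle$ be its critical sequence, $j_0=j$ and $j_{n+1}=j_n(j_n)$, each $j_n\colon L(V_{\kappa+1})\to L(V_{\kappa+1})$ is elementary with critical sequence $\langle\kappa_m\mid m\geq n\rangle$, and the direct limit $M_\omega$ of these embeddings is well-founded.
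\end{fact}

We identify $M_\omega$ with its transitive collapse and write $j_{n,\omega}$ for the limit maps. The plan is to transfer the effect of the collapse from Solovay extensions to $L(V_{\kappa+1})$, by means of the next theorem. It is a variant of Woodin--Cramer generic absoluteness \cite[Theorem 82]{Cra17}.

\begin{theorem}\label{thm: transfer}
Let $\Phi$ be a sentence, and suppose that $(V_{\kappa+1},\in,A)\models\Phi$ for some $A\s V_{\kappa+1}$ in $L(V_{\kappa+1})$. Then, in a generic extension of $V$, there are a model $\bar V$ and a $(\kappa,\lambda)$-Solovay extension $\bar W$ of $\bar V$, for some $\lambda$, such that $V_\kappa^{\bar W}=V_\kappa$ and
$$\bar W\models\text{``}(V_{\kappa+1},\in,A)\models\Phi\text{ for some }A\s V_{\kappa+1}\text{ in }L(V_{\kappa+1})\text{''}.$$
\end{theorem}

Fix such a $\Phi$. For a transitive set $X$, let $\J(X)$ be the least level of the Jensen hierarchy over $X$ that contains $X$ and some $A\s X$ with $(X,\in,A)\models\Phi$, if there is one. We regard $X$ as a constant of this structure. Put $\J=\J(V_{\kappa+1})$ and, for each formula $\varphi$,
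$$B_\varphi=\{\vec y\in(V_{\kappa+1})^{<\omega}\mid\J\models\varphi(\vec y)\}.$$
A set $Y\s V_{\kappa+1}$, possibly in a generic extension of $V$, is \emph{full} if for all $\varphi$ and all $\vec y\in Y^{<\omega}$, whenever $(\vec y,z)\in B_\varphi$ for some $z$, there is such a $z$ in $Y$.

\begin{lemma}\label{lem: condensation}
Let $Y$ be full and let $\pi\colon\bar Y\to Y$ invert its transitive collapse. Then $\J(\bar Y)$ exists, each of its elements is definable in it from members of $\bar Y$, and
$$\J(\bar Y)\models\varphi(\vec x)\iff\pi(\vec x)\in B_\varphi\qquad\text{for all }\vec x\in\bar Y^{<\omega}.$$
\end{lemma}
\begin{proof}
There is a map, definable over $\J$, from pairs consisting of a finite set of ordinals and a tuple from $V_{\kappa+1}$ onto $\J$ (compare \cite[\S1]{Steel}). Let $Z$ be the set of elements of $\J$ definable from members of $Y$. Any nonempty subset of $\J$ definable from members of $Y$ meets $Z$: choose the tuple by fullness, and then minimize the ordinals. So $Z\prec\J$. By fullness again, $Z\cap V_{\kappa+1}=Y$. By condensation, $Z$ collapses to a level of the Jensen hierarchy over $\bar Y$. The minimality of $\J$ is a first-order property, so this level is $\J(\bar Y)$.
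\end{proof}

\subsection{Inverse limits}
We use square roots and inverse limits of embeddings, following Laver \cite{Lav} and Cramer \cite{Cra15}. A nontrivial elementary $k\colon V_\kappa\to V_\kappa$ acts on $V_{\kappa+1}$ by $k(y)=\bigcup_{\beta<\kappa}k(y\cap V_\beta)$. Operations on tuples are performed coordinatewise.

Let $\E_0$ be the set of such $k$ for which $\vec y\in B_\varphi\Leftrightarrow k(\vec y)\in B_\varphi$, for all $\varphi$ and $\vec y$. Let $\E_{m+1}$ be the set of $k\in\E_m$ such that, for all $\vec y,z$ in $V_{\kappa+1}$ and all $\beta<\crit(k)$, there is $k'\in\E_m$ with
$$\beta<\crit(k')<\crit(k),\qquad k'(\vec y)=k(\vec y),\qquad z\in k'[V_{\kappa+1}].$$
The sets $B_\varphi$ and $\E_m$ are definable in $L(V_{\kappa+1})$ from $\kappa$, so every $j_n$ fixes them.

\begin{lemma}\label{lem: roots}
$j_n\restriction V_\kappa\in\E_m$ for all $n,m<\omega$.
\end{lemma}
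\begin{proof}
We use induction on $m$. The case $m=0$ is clear. Given $\vec y,z$ and $\beta<\kappa_n$, the embedding $j_n\restriction V_\kappa$ witnesses that there is $k'\in\E_m$ with $\beta<\crit(k')<j_n(\kappa_n)$, $k'(j_n(\vec y))=j_n(j_n(\vec y))$ and $j_n(z)\in k'[V_{\kappa+1}]$. Pulling this statement back by $j_n$ gives the required $k'$.
\end{proof}

A sequence $\vec k=\langle k_i\mid i<\omega\rangle$ is \emph{good} if the critical points $\gamma_i=\crit(k_i)$ are strictly increasing and $k_i\in\E_{m_i}$ for some $m_i$ tending to infinity. Its \emph{height} is $\bar\kappa=\sup_i\gamma_i\leq\kappa$. A \emph{thread} along $\vec k$ is a sequence $\langle y_i\mid i<\omega\rangle$ in $V_{\kappa+1}$ with $k_i(y_{i+1})=y_i$ for all $i$. Then $y_i$ and $y_{i+1}$ agree on $V_{\gamma_i}$, and the \emph{limit} of the thread is $\bigcup_i(y_i\cap V_{\gamma_i})\in V_{\bar\kappa+1}$.

\begin{lemma}\label{lem: threads}
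Let $\vec k$ be good of height $\bar\kappa$. Every $x\in V_{\bar\kappa+1}$ is the limit of a unique thread. If $K(x)$ denotes the first term of that thread, then $K$ is an $\in$-isomorphism of $V_{\bar\kappa+1}$ onto its range.
\end{lemma}
\begin{proof}
For $i\leq n$ put $k_{i,n}=k_i\circ\dots\circ k_n$ and $\delta_{i,n}=k_{i,n}(\gamma_n)$. The ordinals $\delta_{i,n}$ increase strictly with $n$. Their suprema $\eta_i\geq\bar\kappa$ satisfy $\eta_{i+1}\leq\eta_i$, and $k_i(\eta_{i+1})=\eta_i$ whenever $\eta_{i+1}<\kappa$. If some $\eta_i$ were below $\kappa$, then for large $i$ the embedding $k_i$ would have a fixed point in $(\gamma_i,\kappa)$. This contradicts Kunen's theorem, so $\eta_i=\kappa$ for all $i$.

A thread with limit $x$ must satisfy
$$y_i\cap V_{\delta_{i,n}}=k_{i,n}(x\cap V_{\gamma_n})\qquad(i\leq n).$$
These equations cohere, because $k_m$ fixes $x\cap V_{\gamma_n}$ and $\gamma_n$ for $m>n$. So they define the unique thread with limit $x$. They also show that $K$ is injective. If $x\in V_{\bar\kappa}$, then $K(x)=k_{0,n}(x)$ for large $n$, and hence $x\in x'\Leftrightarrow K(x)\in K(x')$. If $x$ has rank $\bar\kappa$, then $K(x)$ has rank $\kappa$ and both sides are false.
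\end{proof}

We call $K$ the \emph{inverse limit} of $\vec k$. The next lemma is a form of Cramer's inverse limit reflection. What matters for us is that its left side does not depend on $\vec k$.

\begin{lemma}\label{lem: coherence}
If $K$ is the inverse limit of a good sequence of height $\bar\kappa$, then $\J(V_{\bar\kappa+1})$ exists and, for all $\varphi$ and $\vec x$,
$$\J(V_{\bar\kappa+1})\models\varphi(\vec x)\iff K(\vec x)\in B_\varphi.$$
\end{lemma}
\begin{proof}
Force with the finite restrictions of inverse limits of good sequences of height $\bar\kappa$, ordered by extension. The generic $\pi$ is an $\in$-isomorphism of $V_{\bar\kappa+1}$ onto a subset of $V_{\kappa+1}$. For any given $\vec x$ we can arrange $\pi(\vec x)=K(\vec x)$. By Lemma~\ref{lem: condensation}, it suffices to show that $\ran(\pi)$ is full. This follows by density from the next claim.

\begin{claim}
Let $\vec k$ be any good sequence of height $\bar\kappa$, with inverse limit $K$. Suppose that $(K(\vec x),z)\in B_\varphi$ for some $z$. Then there are a good sequence of height $\bar\kappa$, with inverse limit $K'$, and $\bar z\in V_{\bar\kappa+1}$, such that $K'(\vec x)=K(\vec x)$ and $(K(\vec x),K'(\bar z))\in B_\varphi$.
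\end{claim}
\begin{proof}[Proof of claim]
Let $\langle\vec y_i\rangle$ be the thread with limit $\vec x$. Choose $n\geq1$ with $m_i\geq1$ for all $i\geq n$. Since $k_0,\dots,k_{n-1}\in\E_0$, there is $z_n$ with $(\vec y_n,z_n)\in B_\varphi$. For $i<n$ put $k'_i=k_i$ and $z_i=k_i(z_{i+1})$. Then $(\vec y_0,z_0)\in B_\varphi$. For $i\geq n$, recursively choose $k'_i\in\E_{m_i-1}$ and $z_{i+1}$ with
$$\gamma_{i-1}<\crit(k_i')<\gamma_i,\qquad k'_i(\vec y_{i+1})=\vec y_i,\qquad k_i'(z_{i+1})=z_i.$$
Then $\vec k'$ is good of height $\bar\kappa$. Along it, $\langle\vec y_i\rangle$ is still a thread with limit $\vec x$, and $\langle z_i\rangle$ is a thread. Let $\bar z$ be the limit of $\langle z_i\rangle$.
\end{proof}
This proves the lemma.
\end{proof}

\subsection{The $\omega$-th iterate}
Recall that $j_{0,\omega}(\kappa_0)=\kappa$ and $V_\kappa^{M_\omega}=V_\kappa$. Let $\vec x$ be a tuple from $V_{\kappa+1}$. A \emph{$\varphi$-certificate} for $\vec x$ is a sequence $\langle(k_i,\vec y_i)\mid i<\omega\rangle$ of elements of $M_\omega$, possibly lying in a generic extension of $V$, such that:
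\begin{itemize}
\item $k_i\in j_{0,\omega}(\E_i)$, and the $\gamma_i=\crit(k_i)$ increase strictly with supremum $\kappa$;
\item each $\vec y_i$ is a tuple from $j_{0,\omega}(V_{\kappa+1})$, with $k_i(\vec y_{i+1})=\vec y_i$ and $\vec y_0\in j_{0,\omega}(B_\varphi)$;
\item $\vec y_i\cap V_{\gamma_i}=\vec x\cap V_{\gamma_i}$.
\end{itemize}

\begin{lemma}\label{lem: certificates}
$\vec x\in B_\varphi$ if and only if $\vec x$ has a $\varphi$-certificate.
\end{lemma}
\begin{proof}
If $\vec x\in B_\varphi$, put $k_i=j_{i+1,\omega}(j_i\restriction V_\kappa)$ and $\vec y_i=j_{i,\omega}(\vec x)$. Then $\crit(k_i)=\kappa_i$ and $k_i(\vec y_{i+1})=j_{i+1,\omega}(j_i(\vec x))=\vec y_i$. By Lemma~\ref{lem: roots}, this is a $\varphi$-certificate.

For the converse, let $R\in L(V_{\kappa+1})$ be the tree of finite sequences
$$\langle(k_i,\vec y_i,k_i',\vec y_i\,',n_i)\mid i<n\rangle$$
that satisfy the following, wherever the indices are below $n$:
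\begin{itemize}
\item $k_i,k'_i\in\E_i$, and their critical points $\gamma_i$ and $\gamma_i'$ increase strictly;
\item $k_i(\vec y_{i+1})=\vec y_i$ and $k'_i(\vec y_{i+1}\,')=\vec y_i\,'$, with $\vec y_0\in B_\varphi$ and $\vec y_0\,'\in B_{\neg\varphi}$;
\item $\vec y_i$ and $\vec y_i\,'$ agree on $V_{\min(\gamma_i,\gamma_i')}$;
\item $n_i<\omega$ and $\max(\gamma_i,\gamma'_i)<\min(\gamma_{n_i},\gamma'_{n_i})$.
\end{itemize}
A branch of $R$ would give two good sequences of the same height, and threads along them with the same limit, one starting in $B_\varphi$ and the other in $B_{\neg\varphi}$. Lemma~\ref{lem: coherence} rules this out. So $R$ has a rank function in $L(V_{\kappa+1})$, and $j_{0,\omega}(R)$ has one in $M_\omega$. Hence $j_{0,\omega}(R)$ has no branch in any generic extension of $V$.

If $\vec x\notin B_\varphi$, then $\vec x$ has a $\neg\varphi$-certificate. Together with a $\varphi$-certificate, it would give such a branch.
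\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: transfer}]
Let $\bar V=j_{0,\omega}(V_\kappa)$ and $\lambda=j_{0,\omega}(\kappa_1)$. In $V_\kappa$, the cardinal $\kappa_0$ is $\kappa_1$-supercompact, $\kappa_1$ is inaccessible, and $\zfc+\gch$ holds. By elementarity and Fact~\ref{fact: Mer}, $\bar V$ has a $(\kappa,\lambda)$-Solovay poset $\bP$.

We have $\bar V\s_\kappa V$. Moreover $V$ covers $\lambda$ over $\bar V$, because $\lambda$ is the union of the small sets
$$j_{n,\omega}[\kappa_{n+1}]=j_{n+2,\omega}\big((j_{n+1}\circ j_n)[\kappa_{n+1}]\big).$$
By Lemma~\ref{lem: constellation}(a), in a generic extension of $V$ there is a $\bar V$-generic $G^*\s\bP$ such that all subsets of $\kappa$ in $\bar W=\bar V[G^*]$ lie in $V$. So $Y=V_{\kappa+1}^{\bar W}$ is a transitive subset of $V_{\kappa+1}$. Since $\bar V$ is a rank initial segment of $M_\omega$, the filter $G^*$ is $M_\omega$-generic and $Y=V_{\kappa+1}^{M_\omega[G^*]}$.

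\begin{claim}
$Y$ is full.
\end{claim}
\begin{proof}[Proof of claim]
Let $\vec x\in Y^{<\omega}$ and suppose that $(\vec x,z)\in B_\varphi$. In $M_\omega[G^*]$, fix $\langle\eta_i\mid i<\omega\rangle$ cofinal in $\kappa$. Let $S$ be the tree of finite sequences $\langle(k_i,\vec y_i,w_i,n_i)\mid i<n\rangle\in M_\omega$ such that, wherever the indices are below $n$:
\begin{itemize}
\item $k_i\in j_{0,\omega}(\E_i)$, with strictly increasing critical points $\gamma_i<\kappa$;
\item $k_i(\vec y_{i+1},w_{i+1})=(\vec y_i,w_i)$ and $(\vec y_0,w_0)\in j_{0,\omega}(B_\varphi)$;
\item $\vec y_i\cap V_{\gamma_i}=\vec x\cap V_{\gamma_i}$, $n_i<\omega$ and $\gamma_{n_i}>\eta_i$.
\end{itemize}
A $\varphi$-certificate for $(\vec x,z)$ yields a branch of $S$ in an outer model. So $S$ has no rank function in $M_\omega[G^*]$, and there it has a nonempty subtree $S'$ without terminal nodes.

We need a branch of $S'$ in $M_\omega[G^*]$, where choice may fail. The model $M_\omega$ satisfies $\dc_{j_{0,\omega}(\kappa)}$, and in it $\bP$ is well-orderable of size less than $j_{0,\omega}(\kappa)$. Closing off in $\omega$ steps, we find in $M_\omega$ a well-orderable set $Z\ni\emptyset$ with this property: if $s\in Z$, $p\in\bP$, and $p\Vdash\check t\in\dot S'$ for some immediate successor $t$ of $s$, then there is such a $t$ in $Z$. Then $S'\cap Z$ is well-orderable and has no terminal nodes, so it has a branch in $M_\omega[G^*]$.

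For this branch put $z'=\bigcup_i(w_i\cap V_{\gamma_i})$. Then $z'\in Y\s V_{\kappa+1}$, and the branch gives a $\varphi$-certificate for $(\vec x,z')$. By Lemma~\ref{lem: certificates}, $(\vec x,z')\in B_\varphi$.
\end{proof}

By Lemma~\ref{lem: condensation}, $\J(Y)$ exists, and in $M_\omega[G^*]$ it is a surjective image of $\omega\times Y^{<\omega}$. As $Y$ is well-orderable in $\bar W$, the height of $\J(Y)$ is less than $j_{0,\omega}(\kappa)$. Hence $\J(Y)\in L(V_{\kappa+1})^{\bar W}$, which proves the theorem.
\end{proof}

\subsection{Preserving the measure}
Consider the following two assertions about a singular strong limit $\kappa$ of cofinality $\omega$. In both, $\bC$ ranges over the posets associated to collapsing sequences.
\begin{enumerate}
\item[$(\dagger)$] Let $\dot f\s(\kappa^+\times\kappa)\times\bC$ be a name in $L(\Pow(\kappa))$, and suppose that $p\Vdash\dot f\colon\kappa^+\to\kappa$. Then there is $q\leq p$ such that the equivalence relation
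$$\alpha\sim_q\beta\iff q\Vdash\dot f(\alpha)=\dot f(\beta)$$
has at most $\kappa$ classes.
\item[$(\ddagger)$] For every name $\dot A\s{}^\omega\kappa\times\bC$ in $L(\Pow(\kappa))$, the poset $\bC$ forces that $\dot A$ has the $\kappa$-$\psp$.
\end{enumerate}

\begin{lemma}\label{lem: daggers}
Both assertions hold in every Solovay extension $W$ of a model $M$.
\end{lemma}
\begin{proof}
Let $H\s\bC$ be $W$-generic. By Theorem~\ref{thm: preservation}, $W[H]$ is a Solovay extension of $M$. By Lemma~\ref{lem: collapse}(c), $\dot A_H$ and $\dot f_H$ lie in $L(\Pow(\kappa))^{W[H]}$. So $(\ddagger)$ follows from Theorem~\ref{thm: abstract}.

For $(\dagger)$, take $H$ with $p\in H$. By Corollary~\ref{cor: capturing}, $\dot f_H=\dot e_g$ for some $g$ generic over $M$ for a poset $\bQ\in V_\lambda^M$. In $M$, partition $\lambda$ according to the value of the map
$$\alpha\mapsto\{(r,\xi)\in\bQ\times\kappa\mid r\Vdash\dot e(\alpha)=\xi\}.$$
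There are fewer than $\lambda$ pieces, so at most $\kappa$ many in $W$. The function $\dot f_H$ is constant on each piece. Any $q\leq p$ in $H$ that forces this is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: I0}]
We first check that $(\dagger)$ and $(\ddagger)$ hold in $V$. The names in question are subsets of $\Her(\kappa^+)$, and $\bC$ is definable over $\Her(\kappa^+)$ from its collapsing sequence. What $(\dagger)$ says about $\dot f$ is first-order over $(\Her(\kappa^+),\in,\dot f)$, since having at most $\kappa$ classes means that some $\beta<\kappa^+$ meets them all.

The same is true of $(\ddagger)$. The $\kappa$-$\psp$ of a given set is expressed by quantifying over $\kappa$ and its subsets, since continuous maps and closed sets are coded by such subsets. By Lemma~\ref{lem: collapse}(a), subsets of $\kappa$ have names coded in $\Her(\kappa^+)$. So the usual recursion defines the forcing relation for this one formula over $(\Her(\kappa^+),\in,\dot A)$.

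When $|V_\kappa|=\kappa$, the structure $\Her(\kappa^+)$ is uniformly interpretable in $V_{\kappa+1}$. Thus the failure of either assertion has the form ``$(V_{\kappa+1},\in,A)\models\Phi$ for some $A\in L(V_{\kappa+1})$''. By Theorem~\ref{thm: transfer}, a failure in $V$ would give a failure in a Solovay extension, contradicting Lemma~\ref{lem: daggers}.

Now fix a collapsing sequence and let $H\s\bC$ be $V$-generic. By Lemma~\ref{lem: collapse}, in $V[H]$ the cardinal $\kappa=\aleph_\omega$ is a strong limit, $\kappa^+$ is preserved, and
$$N:=L(\Pow(\aleph_\omega))^{V[H]}=L(V_{\kappa+1})^V[H].$$
By Fact~\ref{fact: I0}, let $U$ be a nonprincipal $\kappa^+$-complete ultrafilter on $\kappa^+$ in $L(V_{\kappa+1})^V$. Let $f\colon\kappa^+\to\kappa$ belong to $N$. It has a name $\dot f$ as in $(\dagger)$. By density there is $q\in H$ such that $\sim_q$ has at most $\kappa$ classes. The relation $\sim_q$ belongs to $L(V_{\kappa+1})^V$, so one of its classes is in $U$, and $f$ is constant on that class. Therefore $U$ generates a nonprincipal $\kappa^+$-complete ultrafilter in $N$. That is, $\aleph_{\omega+1}$ is measurable in $N$.

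Since $\bC$ adds no $\omega$-sequences, every subset of ${}^\omega\kappa$ in $N$ has a name as in $(\ddagger)$. This gives (1). Clause (4) follows in $\zf$ from the measurability of $\kappa^+$, and Lemma~\ref{lem: consequences} gives the remaining clauses.
\end{proof}

\section{Open Questions}\label{sec: questions}

The measure in Theorem~\ref{thm: I0} is inherited from $I_0$, while the one in Theorem~\ref{thm: main} has to be added as a parameter. We do not know how much of the gap between the two hypotheses is needed.

\begin{question}
Is it consistent, relative to supercompact cardinals, that $\aleph_\omega$ is a strong limit and $\aleph_{\omega+1}$ is measurable in $L(\Pow(\aleph_\omega))$?
\end{question}

Theorems~\ref{thm: abstract} and~\ref{thm: preservation} use no large cardinals beyond those needed to produce some Solovay extension.

\begin{question}
What is the consistency strength of the existence of a $(\kappa,\lambda)$-Solovay extension?
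\end{question}

\end{document}
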